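\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{bigprop}[bigthm]{Proposition}
\newtheorem{bigques}[bigthm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{out}{Outline}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\begin{document}
\title[Poincar\'e handles]{Poincar\'e Handles\\ in\\ Low Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that homotopy finite Poincar\'e duality spaces of dimension five, six and seven admit handle structures, with no restriction on the fundamental group. Combined with a recent theorem of Klein, this settles the existence problem in all dimensions at least five. We also prove existence for all simply connected Poincar\'e spaces of dimension four, including those that are not homotopy equivalent to smooth manifolds.
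\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Handles}
A closed smooth manifold can be taken apart by a Morse function. As the function increases through a critical value of index $j$, the sublevel set acquires a handle $D^j\times D^{d-j}$, attached along an embedded copy of $S^{j-1}\times D^{d-j}$ in the level set. Much of the classification theory of manifolds rests on this description.

A Poincar\'e duality space, in the sense of Spivak \cite{Spivak} and Wall \cite{Wall_PC}, has no local structure with which to do Morse theory. The conclusion of Morse theory still makes sense for it. One asks that the levels be Poincar\'e spaces, and that each handle be attached along a \emph{Poincar\'e embedding}, that is, along a homotopy theoretic decomposition of the level
\[
N\simeq (S^{j-1}\times D^{d-j})\cup_{S^{j-1}\times S^{d-j-1}}C
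\]
in which $(C,S^{j-1}\times S^{d-j-1})$ is a Poincar\'e pair. The result is called a \emph{handle structure} (Definition \ref{defn:handle}). Throughout, Poincar\'e spaces are homotopy finite. They need not be orientable or simple.

Which Poincar\'e spaces admit a handle structure? Decompositions into handles, and more generally into manifold ``patches,'' were studied in high dimensions by Levitt \cite{Levitt}, Jones \cite{Jones}, Hodgson \cite{Hodgson}, and Hausmann and Vogel \cite{HV}; see \cite{Klein_survey} for a survey. The best general result known to us is due to Klein \cite[thm.~D]{Klein_surgery}: every Poincar\'e space of dimension $d\ge 8$ has a handle structure. Our aim is to treat the dimensions below eight.

\subsection{Dimensions five, six and seven}
Our first result is:

\begin{bigthm}\label{bigthm:567}
Every Poincar\'e space $X$ of dimension $5$, $6$ or $7$ admits a handle structure. If the dimension is $5$, then moreover $X\simeq Q\cup_hQ'$, where $Q$ and $Q'$ are compact smooth manifolds and $h\colon\partial Q\to\partial Q'$ is a homotopy equivalence.
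\end{bigthm}

Together with Klein's theorem, this gives:

\begin{bigcor}\label{bigcor:high}
Every Poincar\'e space of dimension at least five admits a handle structure.
\end{bigcor}

\begin{rem}
In dimensions six and seven, the case in which the Spivak fibration has a vector bundle reduction is an easy consequence of the $\pi$-$\pi$ theorem. The difficulty comes from the exotic class of Gitler and Stasheff \cite{GS}, which lies in $H^3(X;\Z/2)$. We show that after $X$ is cut in half, this class can be carried by a single $3$-handle in each half.
\end{rem}

\subsection{Dimension four}
A topological $4$-manifold has a handle decomposition only if it is smoothable \cite[\S9.2]{FQ}. By the theorems of Rochlin and Donaldson \cite{Donaldson}, many simply connected Poincar\'e spaces of dimension four are therefore not homotopy equivalent to any topological handlebody. Our second result says that these obstructions disappear in the Poincar\'e category.

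\begin{bigthm}\label{bigthm:four}
Let $X$ be a simply connected Poincar\'e space of dimension four with second Betti number $m$. Then $X$ admits a handle structure with one $0$-handle, $m$ $2$-handles, one $4$-handle and no others. All of its nonempty levels are lens spaces.
\end{bigthm}

Here $S^3$ counts as a lens space. The flexibility behind Theorem \ref{bigthm:four} is that homotopy equivalent lens spaces need not be homeomorphic.

\begin{bigcor}\label{bigcor:sphere}
Let $X$ be as in Theorem \ref{bigthm:four}, and let $v\in H_2(X)$ be a primitive class with $v\cdot v\ne0$. Then $v$ is represented by a Poincar\'e embedded $2$-sphere with simply connected complement.
\end{bigcor}

\begin{rem}
The corollary applies to the class $(3,1)$ in $\mathbb CP^2\#\overline{\mathbb CP}{}^2$, which by Kervaire and Milnor \cite{KM} contains no smoothly embedded sphere.
\end{rem}

\subsection{What remains}
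In dimension three the answer is negative. This is a direct consequence of known results, and we record it to complete the picture.

\begin{bigprop}\label{bigprop:three}
A Poincar\'e space of dimension three admits a handle structure if and only if it is homotopy equivalent to a closed manifold. There are examples admitting none.
\end{bigprop}

Poincar\'e spaces of dimension at most two are homotopy equivalent to manifolds, and a simply connected one of dimension three is a homotopy sphere. Hence every simply connected Poincar\'e space, of any dimension, admits a handle structure. For general fundamental groups exactly one dimension is left undecided. We have not been able to answer the following.

\begin{bigques}
Is there a Poincar\'e space of dimension four which admits no handle structure?
\end{bigques}

\begin{out}
In \S2 we fix definitions and state the theorems that we use. In \S3 we realize unimodular forms by chains of lens spaces. In \S4 we study a modification of the top cell of the boundary of a Poincar\'e pair. The five dimensional smoothing result is in \S5. The results stated above are proved in \S6.
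\end{out}

\section{Preliminaries}

\subsection{Conventions}
Spaces have the homotopy type of CW complexes. A map $N\to P$ is regarded as a pair $(P,N)$ by passing to the mapping cylinder, and unions along maps are homotopy pushouts. Poincar\'e spaces, pairs and triads are those of \cite{Wall_PC}, and are homotopy finite. A union of Poincar\'e pairs along common boundary components is again a Poincar\'e pair \cite[thm.~2.1]{Wall_PC}. We write $w$ for the orientation character. Manifolds are smooth and compact.

We will use Wall's disk theorem \cite[thm.~2.4]{Wall_PC}. A connected Poincar\'e space $N$ of dimension $\ell\ge4$ can be written as
\[
N\simeq N_0\cup_{S^{\ell-1}}D^\ell,
\]
where $N_0$ is a finite complex of dimension at most $\ell-1$. For any such decomposition, the top cell carries the fundamental class and $(N_0,S^{\ell-1})$ is a Poincar\'e pair.

\subsection{Handle structures}
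Fix $0\le j\le d$ and put $T=S^{j-1}\times S^{d-j-1}$. Given a Poincar\'e pair $(C,T)$ of dimension $d-1$, possibly empty or disconnected, set
\begin{align*}
E&=C\cup_T(D^j\times D^{d-j}),\\
\partial_-E&=C\cup_T(S^{j-1}\times D^{d-j}),\\
\partial_+E&=C\cup_T(D^j\times S^{d-j-1}).
\end{align*}
We call $(E;\partial_-E,\partial_+E)$ an \emph{elementary cobordism} of index $j$.

\begin{defn}\label{defn:handle}
A \emph{handle structure} on a Poincar\'e pair $(W,N)$ consists of elementary cobordisms $E_1,\dots,E_r$ with $\partial_-E_1=\emptyset$, homotopy equivalences $\partial_+E_i\simeq\partial_-E_{i+1}$, and a homotopy equivalence of pairs
\[
(E_1\cup\dots\cup E_r,\ \partial_+E_r)\simeq(W,N).
\]
The spaces $\partial_+E_i$ are the \emph{levels}. A Poincar\'e space is treated as a pair with $N=\emptyset$.
\end{defn}

Thus each stage is obtained from the previous one by attaching a handle along a codimension zero Poincar\'e embedding in its boundary.

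\begin{lem}\label{lem:glue}
\begin{enumerate}
\item If $Q$ is a manifold, then $(Q,\partial Q)$ has a handle structure.
\item If $(P,N)$ and $(P',N)$ have handle structures, so does $P\cup_NP'$.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement is Morse theory. For the second, interchanging $\partial_-$ and $\partial_+$ turns an elementary cobordism of index $j$ into one of index $d-j$. Follow the cobordisms of $P$ by those of $P'$ in reverse order.
\end{proof}

\subsection{Embedding and surgery}
We rely on the following results.

\begin{thm}[Klein {\cite[thm.~A]{Klein_emb}}]\label{thm:emb}
Let $X$ be a Poincar\'e space of dimension $d$, let $K$ be a finite complex of dimension at most $k$, and let $f\colon K\to X$ be $r$-connected. Assume $k\le d-3$ and $r\ge2k-d+2$. Then
\[
X\simeq P\cup_NP',
\]
where $(P,N)$ and $(P',N)$ are Poincar\'e pairs of dimension $d$, the map $P\to X$ is equivalent to $f$, and $N\to P$ is $(d-k-1)$-connected.
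\end{thm}

\begin{thm}[Wall {\cite[thm.~3.3, \S17D]{Wall_book}}]\label{thm:pipi}
Let $(P;N_0,D)$ be a Poincar\'e triad of dimension at least six, with $P$ and $N_0$ connected and $\pi_1N_0\to\pi_1P$ an isomorphism. A degree one normal map from a manifold triad to $(P;N_0,D)$ which is an equivalence of pairs over $(D,\partial D)$ is normally cobordant, relative to $D$, to a homotopy equivalence of triads.
\end{thm}

\begin{thm}[Wall {\cite[thm.~3]{Wall_conn}}]\label{thm:conn}
Let $Q$ be a connected $n$-manifold such that $(Q,\partial Q)$ is $r$-connected, where $r\le n-4$. Then $Q$ is obtained from a collar on $\partial Q$ by attaching handles of index greater than $r$.
\end{thm}

\begin{thm}[Cappell and Shaneson {\cite[thms.~2.1, 3.1]{CS}}]\label{thm:CS}
\begin{enumerate}
\item Let $f$ be a degree one normal map from a closed $4$-manifold to a connected Poincar\'e space, whose obstruction in $L_4^h(\pi,w)$ vanishes. Then for some $t$, the connected sum of $f$ with $t$ copies of the identity of $S^2\times S^2$ is normally cobordant to a homotopy equivalence.
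\item Let $M$ be a closed connected $4$-manifold and $\sigma\in L_5^h(\pi_1M,w)$. Then for some $t$, there is a normal cobordism with obstruction $\sigma$ from the identity of $M\#t(S^2\times S^2)$ to a homotopy equivalence.
\end{enumerate}
\end{thm}

\section{Chains of lens spaces}

\subsection{Bases with coprime minors}
The two lemmas in this subsection are elementary, and bases of this kind are classical in the arithmetic of quadratic forms. We include the proofs. The determinant of the empty matrix is $1$.

\begin{lem}\label{lem:generator}
Let
\[
B=\begin{pmatrix}A&a\\ a^T&c\end{pmatrix}
\]
be a symmetric integer matrix, where $a$ is a column vector. Suppose that $\det A$ is nonzero and prime to $\det B$. Then $a$ generates the cokernel of $A$.
\end{lem}

\begin{proof}
The cokernel has order $|\det A|$, and
\[
\det B/\det A=c-a^TA^{-1}a.
\]
If $ka$ lies in the image of $A$, then $k\,a^TA^{-1}a$ is an integer. The fraction on the left is in lowest terms, so $\det A$ divides $k$.
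\end{proof}

Call a symmetric integer matrix \emph{admissible} if its leading principal minors $p_0=1,p_1,\dots,p_m$ are nonzero and $\gcd(p_{i-1},p_i)=1$ for all $i$.

\begin{lem}\label{lem:admissible}
Let $B$ be a symmetric integer matrix whose cokernel is finite and cyclic. Then the bilinear form defined by $B$ has a basis in which its matrix is admissible.
\end{lem}

\begin{proof}
We use induction on the rank $m$, the cases $m\le1$ being trivial. Let $B^\sharp$ be the adjugate of $B$. If $\phi\in\Z^m$ is a primitive linear functional, then the restriction of the form to $\ker\phi$ has determinant $\phi^TB^\sharp\phi$. One sees this in a basis for which $\phi$ is the last coordinate.

Let $\ell$ be a prime dividing $\det B$. As the cokernel is cyclic, $B$ has corank one modulo $\ell$. So $B^\sharp$ is symmetric of rank one modulo $\ell$, say $B^\sharp\equiv\lambda yy^T$ with $\lambda$ and $y$ nonzero. Then $\phi^TB^\sharp\phi\equiv\lambda(y^T\phi)^2$, which is nonzero for $\phi$ outside a hyperplane. By the Chinese remainder theorem there is a $\phi$ for which $\phi^TB^\sharp\phi$ is prime to $\det B$. This number is nonzero if $|\det B|>1$. If $|\det B|=1$, we simply choose $\phi$ so that it is nonzero. Dividing $\phi$ by the greatest common divisor of its entries, we may assume that it is primitive.

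By Lemma \ref{lem:generator}, the form on $\ker\phi$ has finite cyclic cokernel. Choose an admissible basis of $\ker\phi$ and extend it to a basis of $\Z^m$.
\end{proof}

\subsection{Cores}
For $a$ and $b$ prime to $p$, let $L(p;a,b)$ be the quotient of $S^3\subset\mathbb C^2$ by
\[
g(z_1,z_2)=(\zeta^az_1,\zeta^bz_2),\qquad \zeta=e^{2\pi i/p}.
\]
We regard $g$ as an element of the fundamental group. By a \emph{core} of a lens space we mean the core circle of one of the solid tori in a genus one Heegaard splitting.

\begin{lem}\label{lem:core}
Let $N$ be homotopy equivalent to a lens space, and let $g$ be any generator of $\pi_1N$. Then there is a lens space $L$ and a homotopy equivalence $L\to N$ which carries an oriented core of $L$ to $g$.
\end{lem}

\begin{proof}
We may write $N=L(p;a,b)$ with $g$ as the preferred generator. By the homotopy classification of lens spaces \cite[\S29]{Cohen}, there is a homotopy equivalence $L(p;1,ab)\to L(p;a,b)$ preserving the preferred generators. In $L(p;1,ab)$, the core $\{z_2=0\}$ represents that generator.
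\end{proof}

\subsection{Attaching a handle}
Say that an oriented Poincar\'e pair $(W,N)$ of dimension four \emph{realizes} a matrix $A$ if
\begin{itemize}
\item $W$ is homotopy equivalent to a wedge of $2$-spheres,
\item $N$ is homotopy equivalent to a lens space, and
\item $A$ is the matrix of the intersection form in some basis of $H_2(W)$.
\end{itemize}

\begin{prop}\label{prop:step}
Let $A$ and $B$ be as in Lemma \ref{lem:generator}, and assume $\det B\ne0$. Suppose that $(W,N)$ realizes $A$. Then there are a lens space $L$, a homotopy equivalence $h\colon L\to N$, and a framing of a core of $L$ with the following property. If $Z$ is the trace of the surgery on this core and $L'$ is the result, then $(W\cup_hZ,L')$ realizes $B$, in a basis extending the given one.
\end{prop}

\begin{proof}
Let $v_1,\dots,v_i$ be the given basis. Since $H_2(N)=0=H_1(W)$, there is an exact sequence
\[
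0\to H_2(W)\to H_2(W,N)\to H_1(N)\to0.
\]
Poincar\'e duality identifies the middle term with $\hom(H_2(W),\Z)=\Z^i$, and the first map with $A$. By Lemma \ref{lem:generator}, the image $g$ of $a$ generates $H_1(N)=\pi_1N$. Choose $h\colon L\to N$ as in Lemma \ref{lem:core}, choose any framing of the core, and put $W'=W\cup_hZ$. Orient $W'$ compatibly with $W$. Up to homotopy, $W'$ is obtained by attaching a $2$-cell to the simply connected space $W$, so it is a wedge of $2$-spheres.

The group $H_2(Z,L)$ is infinite cyclic. Let $e$ be the generator given by the core disk of the handle, oriented so that $h_*\partial e=-g$. By the exact sequence
\[
0\to H_2(W')\to H_2(W,N)\oplus H_2(Z,L)\to H_1(N),
\]
there is a unique $u\in H_2(W')$ mapping to $(a,e)$. The classes $v_1,\dots,v_i,u$ form a basis of $H_2(W')$.

As $N$ is a rational homology sphere, there is an orthogonal splitting
\[
H_2(W';\Q)=H_2(W;\Q)\oplus H_2(Z;\Q).
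\]
In it, $u=A^{-1}a+z$, where $z\in H_2(Z;\Q)$ is the class mapping to $e$. Consequently,
\[
u\cdot v_j=a_j,\qquad u\cdot u=a^TA^{-1}a+z\cdot z.
\]
The number $z\cdot z$ is computed in the manifold $Z$. Up to sign, it is the rational linking number in $L$ of the core with its framed push-off. Adding a twist to the framing therefore changes it by one. Since $u\cdot u$ is an integer for every framing, we can choose the framing so that $u\cdot u=c$. The intersection matrix of $W'$ is then $B$.

Finally, the exterior of a core is a solid torus, so $L'$ is a union of two solid tori. Its first homology is the cokernel of $B$, which is finite. Hence $L'$ is a lens space.
\end{proof}

\section{Twisting the top cell}

In this section $n$ is $6$ or $7$.

\begin{defn}
A \emph{$3$-thickening} is a Poincar\'e pair $(P,N)$ of dimension $n$ such that $P$ is homotopy equivalent to a connected finite complex of dimension at most three, and $N\to P$ is $(n-4)$-connected.
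\end{defn}

In particular, $\pi_1N\cong\pi_1P=:\pi$. Our goal is to show that every $3$-thickening has a handle structure.

\subsection{The twist}
Let $(P,N)$ be a $3$-thickening. Write $N=N_0\cup D^{n-1}$ using the disk theorem, and take a basepoint on the boundary of the disk. For $\Psi\in\pi_{n-1}(P,N_0)$, let
\[
N(\Psi)=N_0\cup_{\partial\Psi}D^{n-1},
\]
equipped with the map to $P$ defined by $\Psi$. The homotopy type of the pair $(P,N(\Psi))$ depends only on the class $\Psi$. We have $N=N(\Phi)$, where $\Phi$ is the class of the top cell of $N$.

Let $\omega$ be the generator of
\[
\pi_{n-1}(D^{n-3},S^{n-4})\cong\pi_{n-2}(S^{n-4})\cong\Z/2.
\]
After collapsing $S^{n-4}$, it stabilizes to $\eta^2$. For $\beta\in\pi_{n-3}(P,N_0)$, the composite $\beta\omega\in\pi_{n-1}(P,N_0)$ satisfies $2(\beta\omega)=0$ and has trivial Hurewicz image. We call $(P,N(\Phi+\beta\omega))$ the \emph{twist} of $(P,N)$ by $\beta$. This is a relative version of the construction behind the exotic $5$-complex of \cite{GS}.

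\begin{lem}\label{lem:poincare}
A twist of a $3$-thickening is a $3$-thickening.
\end{lem}

\begin{proof}
Put $N'=N(\Phi+\beta\omega)$. Only Poincar\'e duality needs to be checked. Let $Y=N_0\cup e\cup e'$, where the $(n-1)$-cells $e$ and $e'$ are attached, and mapped to $P$, by $\Phi$ and $\beta\omega$ respectively. There are maps
\[
N\to Y\leftarrow N'
\]
over $P$, the second of which pinches the top cell.

For dimensional reasons $H_n(P,N_0)=0$ with any coefficients. So classes in $H_n(P,N)$, $H_n(P,N')$ and $H_n(P,Y)$ are determined by their boundaries relative to $N_0$. Since $\Phi$ and $\Phi+\beta\omega$ have the same Hurewicz image, there is a class $[P,N']\in H_n(P,N';\Z^w)$ whose boundary is the top cell of $N'$. Let $\epsilon\in H_n(P,Y;\Z^w)$ be the class with boundary $e'$ that comes from the map of pairs
\begin{equation}\label{eqn:disk}
(D^{n-3},\ S^{n-4}\cup_{\partial\omega}e')\to(P,Y)
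\end{equation}
defined by $\beta$. Comparing boundaries, we obtain
\[
[P,N']=[P,N]+\epsilon\quad\text{in }H_n(P,Y;\Z^w).
\]

Let $\mathcal B$ be a local system on $P$. In what follows, cohomology has coefficients in $\mathcal B$ and homology has coefficients in $\Z^w\otimes\mathcal B$. The groups $H_*(Y,N)$ and $H_*(Y,N')$ are concentrated in degree $n-1$, where they are carried by $e'$. By \eqref{eqn:disk}, $H_n(P,Y)$ maps onto each of them. It follows that
\[
H_j(P,N)\cong H_j(P,Y)\cong H_j(P,N')\qquad\text{for }j<n.
\]
If $u\in H^i(P)$ and $i>0$, then $u\cap\epsilon=0$, because $u$ vanishes on $D^{n-3}$. Hence
\begin{equation}\label{eqn:cap}
\cap[P,N']\colon H^i(P)\to H_{n-i}(P,N')
\end{equation}
is identified with $\cap[P,N]$, and is an isomorphism.

For $i=0$, the target of \eqref{eqn:cap} is the kernel of the homomorphism from the stalk of $\mathcal B$ to $H_{n-1}(P,N_0)$ defined by the top cell. The map \eqref{eqn:cap} is evaluation at the basepoint. The kernel depends only on the Hurewicz image of the top cell, so \eqref{eqn:cap} is again an isomorphism.

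The duality map $H^*(P,N')\to H_{n-*}(P)$ is induced by the transpose of the chain equivalence underlying \eqref{eqn:cap}, so it too is an isomorphism. Every local system on $N'$ extends to $P$, and duality for $N'$ follows from the five lemma.
\end{proof}

\subsection{Smoothing a twist}

\begin{lem}\label{lem:smooth}
There are a class $\beta\in\pi_{n-3}(P,N_0)$, a manifold $Q$ with $\partial Q=M_0\cup D$, where $D$ is an $(n-1)$-disk, and a homotopy equivalence $(Q,M_0)\to(P,N_0)$ which carries $[D]\in\pi_{n-1}(Q,M_0)$ to $\Phi+\beta\omega$.
\end{lem}

\begin{proof}
Give all stable fibrations virtual rank zero, and let $\nu_P$ be the Spivak normal fibration of $(P,N)$. The map
\[
(w_1,w_2)\colon BO\to K(\Z/2,1)\times K(\Z/2,2)
\]
is $4$-connected, and the corresponding map on $BG$ is $3$-connected. Since $P$ has dimension at most three, there is a stable vector bundle $\nu$ over $P$ with the same $w_1$ and $w_2$ as $\nu_P$. The difference $\xi=\nu_P-\nu$ is trivial over the $2$-skeleton. As $\pi_3BG$ is cyclic, $\xi=q^*\xi_0$ for a map $q\colon P\to S^3$ and a stable spherical fibration $\xi_0$ over $S^3$.

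Consider the Thom spectra
\[
T_0=P^\nu/N_0^\nu,\qquad T=P^\nu/N^\nu.
\]
Trivializing $\nu$ over disks defines homomorphisms $\pi_i(P,N_0)\to\pi_i(T_0)$, which we write as $x\mapsto\bar x$. There is a cofiber sequence
\[
S^{n-1}\xrightarrow{\ \bar\Phi\ }T_0\to T\to S^n.
\]
By Atiyah duality for Poincar\'e pairs (\cite{Spivak}, \cite[\S3]{Wall_PC}), $T$ is the $n$-fold suspension of the Spanier--Whitehead dual of $P^\xi$. The collapse $T\to S^n$ and the dual of the inclusion $S^0\to P^\xi$ of a fiber both represent generators of $H^n(T)\cong\Z$. They agree up to sign, since $T$ has dimension $n$. Therefore $\bar\Phi$ is dual, up to sign, to the connecting map $P^\xi/S^0\to S^1$. By naturality, this map factors as
\[
P^\xi/S^0\xrightarrow{\ q\ }(S^3)^{\xi_0}/S^0\simeq S^3\to S^1.
\]
The second stable stem is generated by $\eta^2$. Dualizing, we infer that
\[
\bar\Phi=y\circ\eta^2\qquad\text{for some }y\in\pi_{n-3}(T_0).
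\]

The pair $(P,N_0)$ is $(n-4)$-connected. By the Hurewicz theorem, the map $\pi_{n-3}(P,N_0)\to\pi_{n-3}(T_0)$ is identified with the surjection
\[
H_{n-3}(P,N_0;\Z[\pi])\to H_{n-3}(P,N_0;\Z^w).
\]
Choose $\beta$ with $\bar\beta=y$, and put $\Phi'=\Phi+\beta\omega$. Then $\bar\Phi'=2(y\circ\eta^2)=0$.

By the Pontryagin--Thom theorem, $\pi_{n-1}(T_0)$ is the bordism group of $(n-1)$-manifolds with boundary mapping to $(P,N_0)$, with normal bundle pulled back from $\nu$. The class $\bar\Phi'$ is represented by the top cell $D$ of $N(\Phi')$. A null-bordism of it is a normal map of triads
\[
(Q;M_0,D)\to(P;N_0,D)
\]
which is the identity on $D$. The target is a Poincar\'e triad by Lemma \ref{lem:poincare}. The map has degree one, since the fundamental class of the target is determined by its boundary $[D]$. Now apply Theorem \ref{thm:pipi}.
\end{proof}

\subsection{Twisting a manifold}

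\begin{lem}\label{lem:handle}
Let $Q$ be a connected $n$-manifold such that $(Q,\partial Q)$ is $(n-4)$-connected. Write $\partial Q=M_0\cup D$, where $D$ is an $(n-1)$-disk. Then for every $\beta\in\pi_{n-3}(Q,M_0)$, the pair $(Q,N([D]+\beta\omega))$ has a handle structure.
\end{lem}

\begin{proof}
We first represent $\beta$ by an embedded disk. Note that $\pi_{n-3}(Q,M_0)\cong\pi_{n-3}(Q,\partial Q)$. By Theorem \ref{thm:conn}, this module is generated by the cores of the $(n-3)$-handles in a decomposition of $Q$ relative to $\partial Q$. These cores are disjoint, properly embedded disks, whose boundaries have codimension three in $\partial Q$. Take parallel copies of them and form band sums along suitable arcs in $\partial Q$. This produces a properly embedded disk representing $\beta$.

Let $H=D^3\times D^{n-3}$ be a tubular neighborhood of this disk, and put
\[
A=H\cap\partial Q=D^3\times S^{n-4},\qquad Q_1=\overline{Q\setminus H},\qquad C=\overline{\partial Q\setminus A}.
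\]
Then $Q$ is obtained from $Q_1$ by attaching the $3$-handle $H$ along $S^2\times D^{n-3}$. Move $H$ by an isotopy along the path to the basepoint. We may then assume that
\begin{itemize}
\item $D\subset A$, and $D_0=D\cap\partial A$ is an $(n-2)$-disk in $\partial D$;
\item the basepoint lies on $\partial D_0$;
\item the disk $x\times D^{n-3}$ through the basepoint represents $\beta$.
\end{itemize}

Let $\iota\colon S^{n-4}\to\partial A$ be the inclusion of $x\times S^{n-4}$. Define a self-map $\theta$ of $\partial A=S^2\times S^{n-4}$ which is the identity outside $D_0$, and which on $D_0$ differs from the identity by
\[
\iota\circ\partial\omega\in\pi_{n-2}(\partial A).
\]
It induces the identity on homology, so it is a homotopy equivalence. It commutes up to homotopy with the projection to $S^2$. Hence it extends to a self-equivalence $\Theta$ of the pair $(S^2\times D^{n-3},\partial A)$. Set
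\[
Q_\theta=Q_1\cup_\Theta H,\qquad N_\theta=C\cup_\theta A.
\]
The map $\theta\colon\partial A\to C$ defines a Poincar\'e pair, and hence an elementary cobordism $E$ of index three. The map $\Theta$ gives an equivalence $\partial_-E\simeq\partial Q_1$, and $(Q_\theta,N_\theta)$ is equivalent to $(Q_1\cup E,\partial_+E)$. As $Q_1$ is a manifold, $(Q_\theta,N_\theta)$ has a handle structure.

It remains to identify this pair. Since $H$ is contractible, $\Theta$ extends to a self-map of $H$ which is the identity on $A\setminus D$. Together with the identity of $Q_1$, this extension defines a map $Q_\theta\to Q$. It is a homotopy equivalence by the gluing lemma. The space $N_\theta$ is obtained from $M_0$ by attaching the cell $D$, using $\theta$ on $D_0$ and the inclusion on the rest of $\partial D$. The map $N_\theta\to Q$ is the identity on $M_0$, and it carries this cell into the pair $(H,A_0)$, where $A_0=A\cap M_0$. Using the contractibility of $H$ again, the class of the cell in $\pi_{n-1}(H,A_0)$ is determined by its boundary. That boundary is
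\[
[\partial D]+\iota\circ\partial\omega\in\pi_{n-2}(A_0).
\]
The class of the cell in $\pi_{n-1}(Q,M_0)$ is therefore $[D]+\beta\omega$, as required.
\end{proof}

\begin{prop}\label{prop:thick}
Every $3$-thickening has a handle structure.
\end{prop}

\begin{proof}
Choose $\beta$ and $Q$ as in Lemma \ref{lem:smooth}, and let $\beta'\in\pi_{n-3}(Q,M_0)$ correspond to $\beta$. The equivalence $(Q,M_0)\to(P,N_0)$ carries $[D]+\beta'\omega$ to $\Phi+2(\beta\omega)=\Phi$. So
\[
(P,N)\simeq(Q,N([D]+\beta'\omega)),
\]
and Lemma \ref{lem:handle} applies.
\end{proof}

\section{Stable smoothing in dimension five}

Let $(P,N)$ be a Poincar\'e pair of dimension five with $N$ connected. Using a disk in $N$, we may form the boundary connected sum
\[
(P_t,N_t)=(P,N)\ \natural\ t\,(S^2\times D^3,S^2\times S^2).
\]
The following is a standard form of the $\pi$-$\pi$ theorem in this dimension.

\begin{prop}\label{prop:five}
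Assume that $P$ is connected, that $\pi_1N\to\pi_1P$ is an isomorphism, and that $H^i(P;\mathcal B)=0$ for $i\ge3$ and all local systems $\mathcal B$. Then for all sufficiently large $t$, the pair $(P_t,N_t)$ is homotopy equivalent to $(Q,\partial Q)$ for some manifold $Q$.
\end{prop}

\begin{proof}
The space $G/O$ is simply connected, so the obstructions to a vector bundle reduction of the Spivak fibration lie in degrees at least three. They vanish by hypothesis. We obtain a degree one normal map
\[
f\colon(V,\partial V)\to(P,N).
\]
As in the proof of Lemma \ref{lem:smooth}, it may be taken to be the identity over the chosen disk in $N$. We are free to replace $f$ by its boundary connected sum with copies of the identity of $S^2\times D^3$.

The restriction of $f$ to the boundary bounds over $P$, and $\pi_1N\cong\pi_1P=\pi$. So its obstruction in $L_4^h(\pi,w)$ vanishes. By Theorem \ref{thm:CS}(1), after stabilizing and attaching a normal cobordism to $\partial V$, we may assume that $f$ is a homotopy equivalence on the boundary.

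Then $f$ has an obstruction $\sigma\in L_5^h(\pi,w)$, which is unchanged by further stabilization. By Theorem \ref{thm:CS}(2), after stabilizing again we may attach to $\partial V$ a normal cobordism with obstruction $-\sigma$ whose far end is a homotopy equivalence. The resulting five dimensional problem has zero obstruction, and is solved by surgery relative to the boundary \cite{Wall_book}. This proves the assertion for one value of $t$, and hence for all larger ones.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{bigthm:567}]
We may assume that $X$ is a connected finite complex. Let $d$ be its formal dimension, and let $k=\lfloor d/2\rfloor$. The inclusion of the $k$-skeleton is $k$-connected, and we have $k\le d-3$ and $k\ge2k-d+2$. Theorem \ref{thm:emb} provides a decomposition
\[
X\simeq P\cup_NP',
\]
in which $P$ is equivalent to the $k$-skeleton and $N\to P$ is $(d-k-1)$-connected.

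Since $k\ge2$ and $d-k-1\ge2$, van Kampen's theorem shows that $N$, $P$ and $P'$ all have fundamental group $\pi=\pi_1X$. By excision,
\[
H_i(P',N;\Z[\pi])\cong H_i(X,P;\Z[\pi])=0\qquad\text{for }i\le k.
\]
So $(P',N)$ is $k$-connected. By duality, $H^i(P';\mathcal B)=0$ for $i\ge d-k$ and every $\mathcal B$.

Suppose that $d$ is $6$ or $7$. Then $k=3$, and $P'$ has cohomological dimension at most three. By \cite[thm.~F]{Wall_fin}, it is equivalent to a finite complex of dimension at most three. Hence both $(P,N)$ and $(P',N)$ are $3$-thickenings. The result follows from Proposition \ref{prop:thick} and Lemma \ref{lem:glue}.

Suppose that $d=5$. Then both pairs satisfy the hypotheses of Proposition \ref{prop:five}. At a disk in $N$, take the connected sum of the decomposition of $X$ with $t$ copies of the standard decomposition
\[
S^5=(S^2\times D^3)\cup(D^3\times S^2).
\]
This does not change the homotopy type of $X$, and gives $X\simeq P_t\cup_{N_t}P'_t$. For large $t$, both halves are equivalent to manifolds with boundary. Thus $X\simeq Q\cup_hQ'$, and Lemma \ref{lem:glue} provides a handle structure.
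\end{proof}

Corollary \ref{bigcor:high} is the combination of Theorem \ref{bigthm:567} with \cite[thm.~D]{Klein_surgery}.

\begin{proof}[Proof of Theorem \ref{bigthm:four}]
Orient $X$. Its intersection form is unimodular, so by Lemma \ref{lem:admissible} it has an admissible matrix $B$. Let $B_i$ be the leading $i\times i$ submatrix.

The $0$-handle $(W_0,L_0)=(D^4,S^3)$ realizes the empty matrix $B_0$. Applying Proposition \ref{prop:step} repeatedly, we obtain pairs
\[
(W_i,L_i)=(W_{i-1}\cup_{h_i}Z_i,\ L_i),\qquad 1\le i\le m,
\]
such that $(W_i,L_i)$ realizes $B_i$, each $L_i$ is a lens space, and each $Z_i$ is an elementary cobordism of index two. As $\det B=\pm1$, we have $L_m=S^3$. Attaching a $4$-handle, we obtain a simply connected Poincar\'e space
\[
X'=W_m\cup D^4
\]
with a handle structure of the required kind and with intersection matrix $B$.

Both $X$ and $X'$ are obtained by attaching a $4$-cell to a wedge of $2$-spheres. By the theorem of Whitehead and Milnor \cite{Milnor_4}, the attaching map is determined by the intersection form. So the given isometry of forms is induced by a homotopy equivalence $X'\to X$.
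\end{proof}

\begin{proof}[Proof of Corollary \ref{bigcor:sphere}]
Since $v$ is primitive and the form is unimodular, the form on $v^\perp$ has cyclic cokernel of order $|v\cdot v|$. Choose an admissible basis of $v^\perp$ and extend it to a basis of $H_2(X)$. The last minor is $\pm1$, so the extended basis is admissible. Carry out the preceding proof with it. Then
\[
X\simeq W_{m-1}\cup_{h_m}U,\qquad U=Z_m\cup D^4.
\]
The belt circle of the handle in $Z_m$ is a core of $L_m=S^3$, and so is unknotted. Hence $U$ is a $2$-disk bundle over $S^2$, and the displayed decomposition is a Poincar\'e embedding of its zero section. The complement $W_{m-1}$ is simply connected.

The class of the zero section is nonzero and orthogonal to $H_2(W_{m-1})=v^\perp$. It is primitive, because $H_2(X)/H_2(U)$ injects into the free abelian group $H_2(W_{m-1},L_{m-1})$. So it is $\pm v$, and we orient the sphere accordingly.
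\end{proof}

\begin{ex}
Order the simple roots of $E_8$ so that the first seven span $A_7$ in the usual order. The leading minors are $2,3,\dots,8,1$, so this basis is admissible. We may take $W_7$ to be the linear plumbing on $A_7$. Thus the Poincar\'e space with intersection form $E_8$ is the union of this plumbing and the disk bundle over $S^2$ of Euler number $8$. The two are glued by a homotopy equivalence of lens spaces of order $8$. By Rochlin's theorem, that equivalence is not homotopic to a diffeomorphism.
\end{ex}

\begin{proof}[Proof of Proposition \ref{bigprop:three}]
Closed $3$-manifolds are smoothable, so they have handle structures. Conversely, every Poincar\'e pair of dimension two is equivalent to a compact surface together with its boundary (\cite[\S4]{Wall_PC}, \cite{EM}, \cite{EL}). Also, every homotopy equivalence between closed manifolds of dimension at most two is homotopic to a diffeomorphism. It follows that each elementary cobordism of dimension three is equivalent to a manifold cobordism, and that the gluing maps of a handle structure can be taken to be diffeomorphisms. The union is then a closed manifold.

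Swan \cite{Swan} constructed a finite complex whose fundamental group is the symmetric group on three letters and whose universal cover is homotopy equivalent to $S^3$. It is a Poincar\'e space of dimension three \cite[\S4]{Wall_PC}. By Milnor \cite{Milnor_free}, this group cannot act freely on a closed manifold homotopy equivalent to a sphere. So Swan's complex admits no handle structure.
\end{proof}

\end{document}
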